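\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\Hdim}{\operatorname{H.dim}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Hausdorff dimension of Bers boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bers embedding realizes a Teichm\"uller space of complex dimension $d$ as a bounded domain in $\C^d$, whose boundary is conjectured to be fractal. We prove this for punctured spheres, which occur in every dimension, for the closed surface of genus two, and for tori with at most two punctures. Every nonempty open piece of the Bers boundary has Hausdorff dimension at least $2d-1+\varepsilon$, where $\varepsilon>0$ depends only on the surface. This follows from a uniform estimate for the sections of the domain by all complex lines.
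\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an oriented surface of finite type whose Teichm\"uller space $\T(S)$ has complex dimension $d\ge1$. Each finite area hyperbolic structure $X$ on the mirror image of $S$ gives an embedding of $\T(S)$ onto a bounded domain $B_X$, the \emph{Bers slice}, in the space $Q(X)\cong\C^d$ of bounded holomorphic quadratic differentials.

The Kleinian groups on $\partial B_X$ are well understood. Cusps are dense among them by McMullen \cite{McM91}, and they are classified by Brock, Canary and Minsky \cite{BCM}. Much less is known about the shape of $\partial B_X$, and most of it concerns $d=1$. There Minsky \cite{Min} showed that $\partial B_X$ is a Jordan curve, Miyachi \cite{Miy03} found inward cusps on it, and Goodman \cite{Goo} proved spiralling for such one-dimensional slices. Computer pictures \cite{KSWY} suggest a fractal curve, and Canary \cite[Question 10.7]{Can} asked about its Hausdorff dimension.

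The Bers boundary is expected to be fractal in general; see \cite[\S1]{Miy18}. Its topological dimension is $2d-1$, so in terms of Hausdorff dimension the expectation reads as follows.

\begin{conj}\label{conj}
$\Hdim(\partial B_X)>2d-1$.
\end{conj}

We know of no published case of this inequality. For $d\ge2$ there is a specific difficulty. The mapping class group does not rescale $\C^d$ conformally, so the boundary cannot be treated as a conformal repeller.

\subsection{Main results}
We say that $S$ is \emph{of spherical type} if it is a sphere with $n\ge4$ punctures, a torus with one or two punctures, or the closed surface of genus two. In each case $\T(S)$ is the Teichm\"uller space of a punctured sphere. Since $d=n-3$ for spheres, every dimension occurs.

\begin{theorem}\label{main}
Let $S$ be of spherical type. There is $\varepsilon=\varepsilon(S)>0$ such that
$$\Hdim(\partial B_X\cap V)\ge 2d-1+\varepsilon$$
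for every $X$ and every open set $V\subset Q(X)$ meeting $\partial B_X$.
\end{theorem}

For example, every Bers boundary in genus two is a subset of $\C^3$ of dimension greater than $5$. Theorem \ref{main} comes from a planar statement, which allows no exceptional lines.

\begin{theorem}\label{sections}
Let $S$ be of spherical type. There is $\varepsilon=\varepsilon(S)>0$ with the following property. If $\mathcal L\subset Q(X)$ is a complex line and $U$ is a component of $\mathcal L\cap B_X$, then every nonempty relatively open subset of $\partial U$ has Hausdorff dimension at least $1+\varepsilon$.
\end{theorem}

\begin{corollary}\label{qf}
For $S$ of spherical type, the boundary of quasi-Fuchsian space, in the $2d$-dimensional variety of type-preserving characters, has Hausdorff dimension at least $4d-1+\varepsilon$.
\end{corollary}

We do not prove Conjecture \ref{conj} for other surfaces. The assumption on $S$ is used only in \S\ref{s:final}, and \S\ref{s:remark} explains the obstacle.

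\subsection{Plan of the proof and new ingredients}
A planar boundary that is far from straight at most scales has dimension greater than one. This principle goes back to Makarov \cite{Mak}, Rohde \cite{Roh} and Bishop--Jones \cite{BJ}; see \cite{GJM} for an averaged form. A section $U$ may, however, resemble a half-plane over long ranges of scales, as happens beside a cusp. We show that such ranges must be paid for. We construct a nonnegative function $F$ of location and scale which has bounded increments, and which decreases on average wherever $U$ looks like a half-plane. Drift functions of this kind are familiar from Eskin, Margulis and Mozes \cite{EMM}. In \S\ref{s:crit} we prove that the existence of $F$ implies the dimension bound.

The function $F$ has three terms. Two of them measure the growth of the traces as entire functions on $\mathcal L$; they are studied in \S\ref{s:deg}. The third measures the depth of the varying surface in the thin part of moduli space. Two new results make these terms work together.

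The first is a rigidity statement, uniform over the thin part: suitably normalized traces determine the varying surface (Proposition \ref{rigid}). So this surface cannot stay nearly constant unless the traces grow quickly.

The second concerns a section that looks like a half-plane. There the traces converge to entire functions of order less than one without zeros in the closed half-plane. The Gauss--Lucas argument then excludes critical points. Consequently, curves are pinched at most at a square root rate (Proposition \ref{birth}). This is too slow for the surface to keep moving through the thick part of moduli space, and so it has to descend from the thin part. That descent is the decrease of $F$.

\section{Preliminaries}

The letters $C,c$ denote positive constants which may change from line to line. They depend only on $S$ unless we say otherwise. For standard Teichm\"uller theory we refer to \cite{Hub}. The Teichm\"uller metric $d_T$ is the Kobayashi metric, so holomorphic maps from $(\HH,|dz|/2y)$ to $\T(S)$ are $1$-Lipschitz.

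\subsection{Bers slices}
Put $\Gamma=\pi_1(S)$. For $\varphi\in Q(X)$, let $\rho_\varphi:\Gamma\to \mathrm{SL}_2(\C)$ be the monodromy of $u''+\frac12\varphi u=0$. Its traces are entire functions of $\varphi$. The slice $B_X$ consists of those $\varphi$ whose developing map is a conformal map onto a quasidisk. For such $\varphi$ the group $\rho_\varphi(\Gamma)$ is quasi-Fuchsian. The other component $\Omega$ of its ordinary set uniformizes a point $Y(\varphi)\in\T(S)$, and $Y:B_X\to\T(S)$ is biholomorphic.

We write $Y(\varphi)=\HH/j(\Gamma)$ and let $f:\HH\to\Omega$ be the conformal map with $f\circ j(\gamma)=\rho_\varphi(\gamma)\circ f$. Its Schwarzian derivative descends to a quadratic differential $q$ on $Y(\varphi)$. By Nehari's theorem, the pointwise hyperbolic norm satisfies $|q|\le C$.

The next lemma is known; compare \cite{Shi,McM98}.

\begin{lemma}\label{disk}
$B_X$ is the interior of its closure, and every component of its intersection with a complex line is simply connected.
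\end{lemma}

\begin{proof}
By the $\lambda$-lemma, a connected holomorphic family of univalent developing maps lies in $B_X$ as soon as one member does. This gives the first assertion, since univalence passes to limits.

Let $u_\varphi(z)\in\C^2$ be a normalized pair of solutions. Univalence means that $\det(u_\varphi(z),u_\varphi(z'))/(z-z')$ has no zeros. This expression is entire in $\varphi$, and is a nonzero constant for $z=z'$. Along a Jordan curve in a section of $B_X$, its winding number does not depend on $(z,z')$, hence vanishes. So all developing maps inside the curve are univalent, and they belong to $B_X$.
\end{proof}

\subsection{Lengths and traces}
A \emph{curve} is a nontrivial, nonperipheral conjugacy class in $\Gamma$. Let $\ell_Y(\gamma)$ be its hyperbolic length, and $e_Y(\gamma)$ the square root of its extremal length. For a simple curve $\beta$, the number $\md_Y(\beta)=e_Y(\beta)^{-2}$ is the largest modulus of an annulus around $\beta$. We have
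\begin{equation}\label{ext}
\ell_Y\le Ce_Y,\qquad e_{Y'}\le \exp(d_T(Y,Y'))\,e_Y,\qquad \ell_{Y'}\le \exp(2d_T(Y,Y'))\,\ell_Y .
\end{equation}
For simple curves, $\ell/\pi\le1/\md\le\frac12\ell\exp(\ell/2)$ by \cite{Mas85}. Since $i(\alpha,\beta)\le e_Y(\alpha)e_Y(\beta)$, at most $d$ simple curves satisfy $\md_Y\ge2$.

Put $\Lambda_\varphi(\gamma)=\log^+(\frac12|\tr\rho_\varphi(\gamma)|)$, a plurisubharmonic function of $\varphi$. Along a geodesic of $X$, the differential equation takes the form $u''=(\frac14+O(\|\varphi\|))u$. Gronwall's inequality gives
\begin{equation}\label{order}
\Lambda_\varphi(\gamma)\le C(1+\|\varphi\|)^{1/2}\ell_X(\gamma),\qquad\varphi\in Q(X).
\end{equation}

Now let $\varphi\in B_X$ and $Y=Y(\varphi)$. View $v\in\mathrm{PSL}_2(\R)$ as a unit tangent vector at $v(i)$, and let $E(v)$ be the M\"obius map osculating $f\circ v$ at $i$. Then $E(j(\gamma)v)=\rho_\varphi(\gamma)E(v)$, and $E(vk)=E(v)k$ if $k$ fixes $i$. Along an orbit $v_s$ of the geodesic flow, $E^{-1}E'=\operatorname{diag}(\frac12,-\frac12)+O(|q|)$. Hence
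\begin{gather}
\|E(v_0)^{-1}E(v_s)\|\le\exp\Big(\frac s2+C\int_0^s|q|\Big),\label{frame}\\
\Lambda_\varphi(\gamma)\le\tfrac12\ell_Y(\gamma)+C\int_\gamma|q|\le C\ell_Y(\gamma).\label{trace}
\end{gather}

Let $\beta$ be simple, and place its fixed points at $0$ and $\infty$. A branch of $\log z$ on $\overline\Omega\setminus\{0,\infty\}$ conjugates $\rho_\varphi(\beta)$ to the translation by a number $\tau$, with $\tr\rho_\varphi(\beta)=\pm2\cosh(\tau/2)$. The annulus $\Omega/\langle\beta\rangle$ has modulus at least $\md_Y(\beta)$, and it embeds in the torus $\C/(\tau\mathbb Z+2\pi i\mathbb Z)$. This gives Bers' inequality
\begin{equation}\label{bers}
\md_Y(\beta)\le 2\pi|\Re\tau|/|\tau|^2,\quad\text{so}\quad \md_Y(\beta)\le1+C|\tr^2\rho_\varphi(\beta)-4|^{-1/2}.
\end{equation}

\subsection{Limits}\label{s:lim}
We use two standard compactness facts.

(L1) Let $Y_k=Y(\varphi_k)=\HH/j_k(\Gamma)$ have injectivity radius bounded below at $i$. Conjugate $\rho_k=\rho_{\varphi_k}$ so that $f_k$ has the $2$-jet of the identity at $i$. Along a subsequence, $j_k(\Gamma)$ converges geometrically to a torsion-free lattice $G$, and there are injective homomorphisms $\iota_k:G\to\Gamma$ with $j_k\iota_k\to\mathrm{id}$. Moreover $f_k$ tends to a univalent map $f$, and $\rho_k\iota_k\to\rho$ with $f\circ a=\rho(a)\circ f$ for $a\in G$. For each $a\in G$, the numbers $\ell_{Y_k}(\iota_ka)$ and $e_{Y_k}(\iota_ka)$ are bounded. Indeed $a$ is represented by a fixed immersed annulus in a compact part of $\HH/G$. (Peripheral elements have trace $\pm2$ and need no estimate.)

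(L2) A sequence of discrete faithful representations of such a lattice, in which each element has bounded trace, subconverges after conjugation. The limit is discrete and faithful \cite{Jor}.

\section{A dimension criterion}\label{s:crit}

Our first step uses only function theory. Let $g:\HH\to U$ be a conformal map onto a bounded domain. For a dyadic interval $I=[x,x+|I|)$ put
$$z_I=x+i|I|,\qquad\lambda_I=g(z_I),\qquad r_I=\dist(\lambda_I,\partial U)\asymp|I||g'(z_I)|.$$
The \emph{chart at $I$} is the affine coordinate $\zeta=i+(\lambda-\lambda_I)/(|I|g'(z_I))$. The maps $g_I(z)=\zeta(g(x+|I|z))$ lie in a compact family of univalent maps.

We call $I$ \emph{$\eta$-flat} if $|g_I(z)-z|\le\eta$ whenever $|z|\le1/\eta$ and $\Im z\ge\eta$. A sequence $I_k$, possibly belonging to different maps $g$, is \emph{flat} if $g_{I_k}\to\mathrm{id}$ locally uniformly. Let $D_m(I)$ be the set of the $2^m$ dyadic subintervals of length $2^{-m}|I|$, and let $\mathbb E_mF(I)$ be the mean of a function $F$ over $D_m(I)$.

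\begin{proposition}[Dimension criterion]\label{crit}
Given $A,\eta,T>0$, there is $\varepsilon>0$ with the following property. Suppose that a function $F\ge0$ on the dyadic intervals satisfies:
\begin{enumerate}
\item $|F(J)-F(I)|\le A$ for $J\in D_1(I)$;
\item for every $\eta$-flat $I$ there is $m\le T$ with $\mathbb E_mF(I)\le F(I)-1$.
\end{enumerate}
Then $\Hdim(\partial U\cap V)\ge1+\varepsilon$ for every open set $V$ meeting $\partial U$.
\end{proposition}

In this section constants may depend on $A,\eta,T$. We use Makarov's martingale \cite{Mak},
$$M_I=\lim_{y\to0}\frac1{|I|}\int_I\log|g'(x+iy)|\,dx.$$
Since $|g''/g'|\le C/y$, a primitive of $\log g'$ extends continuously to $\R$, and the limit exists uniformly over normalized maps. Also $M_I=\mathbb E_1M(I)$ and $|M_I-\log|g'(z_I)||\le C$. Let $V_m(I)$ be the mean of $(M_J-M_I)^2$ over $J\in D_m(I)$. It is nondecreasing in $m$.

\begin{lemma}\label{dich}
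There are $m,m'\ge1$ and $v>0$ such that every $I$ satisfies $V_m(I)\ge v$ or $\mathbb E_{m'}F(I)\le F(I)-1$.
\end{lemma}

\begin{proof}
Consider first a normalized univalent map with $V_m([0,1))=0$ for all $m$. The real part of the primitive of $\log g'$ is affine on $[0,1]$, so $\log g'$ extends across $(0,1)$ by reflection. The extension satisfies $|g''/g'|\le C/|y|$. By the maximum principle, applied after multiplying by $(z-x)^2-r^2$, we get $|g''/g'|\le C/r$ on $\mathbb D(x,r/2)$ whenever $[x-r,x+r]\subset(0,1)$. Thus there is $A_1=A_1(\eta)$ such that every dyadic $J\subset[0,1)$ with $\dist(J,\{0,1\})\ge A_1|J|$ is $\eta/2$-flat.

By compactness, for each $m'$ there are $m,v$ such that $V_m(I)<v$ has the following consequence: for $j\le m'$, all but $2A_1+2$ members of $D_j(I)$ are $\eta$-flat.

Descend at random from such an $I$ to $D_{m'}(I)$, always choosing subintervals uniformly. From an $\eta$-flat interval of generation at most $m'-T$, move down the number of generations given by (2). From any other interval, move down one generation. The expected number of moves of the second kind is at most
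$$A_2=T+\sum_{j\ge0}(2A_1+2)2^{-j}.$$
Hence $\mathbb E_{m'}F(I)\le F(I)+AA_2-(m'-A_2)/T$. It remains to take $m'$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
{\bf Step 1.} Call $I$ \emph{rough} if $V_m(I)\ge v$. Fix a small $t>0$ and define a random chain $I_0\supset I_1\supset\cdots$ as follows. If $I_n$ is rough, choose $J\in D_m(I_n)$ with probability $2^{-m}(1+t\Delta)$, where $\Delta=M_J-M_{I_n}$. Otherwise choose $J\in D_{m'}(I_n)$ uniformly. Let $\mu$ be the law of the chain, and $\mu(I_n)$ the probability of its initial segment. All increments below are bounded, so the strong law for martingale differences applies.

The function $F$ has mean increment at most $-1$ at steps that are not rough, and at most $Am$ at rough steps. As $F\ge0$, almost surely the rough steps have lower density at least $1/(Am+1)$.

Put $r_n=r_{I_n}$ and $X_n=\log|I_n|+M_{I_n}=\log r_n+O(1)$. For small $t$, the mean increment of $X_n$ is at most $-1/4$. The mean increment of $X_n-\log\mu(I_n)$ is zero at steps that are not rough. At a rough step it is the average of $(1+t\Delta)(\Delta-\log(1+t\Delta))$ over $D_m(I_n)$. Since $(1+x)\log(1+x)\le x+x^2$, this is at least $t(1-t)V_m\ge tv/2$.

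So $X_n-\log\mu(I_n)$ grows at a definite linear rate, while $X_n\ge X_0-Cn$. Hence there is $\varepsilon>0$, depending only on $A,\eta,T$, such that almost surely
\begin{equation}\label{mass}
\mu(I_n)\le r_n^{1+2\varepsilon}\quad\text{for large }n.
\end{equation}
Also $X_{n'}-X_n\le-(n'-n)/4+o(n')$ for $n'\ge n$. Thus $\lambda_{I_n}$ converges to a point $\xi\in\partial U$, and
\begin{equation}\label{tail}
|\xi-\lambda_{I_n}|\le C\sum_{n'\ge n}r_{n'}\le r_n^{1-\varepsilon/2}\quad\text{for large }n.
\end{equation}

{\bf Step 2.} By Azuma's inequality, with probability at least $1/2$ we have $r_n\le Cr_0\exp(-n/8)$ for all $n$, and so $|\xi-\lambda_{I_0}|\le Cr_0$. The points $\lambda_I$ form a separated net for the hyperbolic metric of $U$. We may therefore choose $I_0$ so that $\xi\in V$ on this event. Take a subevent $Z$ of positive probability on which \eqref{mass} and \eqref{tail} hold for all $n\ge n_0$.

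Let $D$ be a disk of small radius $s$. For a chain in $Z$ with $\xi\in D$, take the first $n$ with $r_n\le s$. Then $n\ge n_0$, $r_n\asymp s$, and $\lambda_{I_n}$ lies within $2s^{1-\varepsilon/2}$ of the center of $D$. Comparing areas, there are at most $Cs^{-\varepsilon}$ such intervals. So $\mu(Z\cap\{\xi\in D\})\le Cs^{1+\varepsilon}$, and the mass distribution principle finishes the proof.
\end{proof}

\section{Reduced length and rigidity}

The second step is to recognize a surface from its traces, with a normalization that stays uniform in the thin part.

Call a simple closed geodesic $\beta$ of $Y$ \emph{short} if $\ell_Y(\beta)\le1$. Its \emph{collar} is its neighborhood of radius $W_\beta=\log(1/\ell_Y(\beta))$. By the collar lemma, the neighborhoods of radius $W_\beta+1$ are disjoint embedded annuli. For a curve $\gamma$ put
$$b_Y(\gamma)=\sum_{\beta\text{ short}}i(\gamma,\beta)W_\beta,\qquad w_Y(\gamma)=\ell_Y(\gamma)-2b_Y(\gamma).$$
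The \emph{reduced length} $w_Y(\gamma)$ is positive, and at least $2\sum_{\beta\text{ short}} i(\gamma,\beta)$.

\begin{proposition}[Rigidity]\label{rigid}
Let $\varphi_k,\tilde\varphi_k\in B_{X_k}$, with surfaces $Y_k,\tilde Y_k$ and monodromies $\rho_k,\tilde\rho_k$. Assume that $d_T(Y_k,\tilde Y_k)\le1$ and that, for every $A$,
$$\sup_{w_{Y_k}(\gamma)\le A}\exp(-b_{Y_k}(\gamma))\,|\tr\rho_k(\gamma)-\tr\tilde\rho_k(\gamma)|\longrightarrow0.$$
Then $d_T(Y_k,\tilde Y_k)\to0$.
\end{proposition}

\subsection{Estimates in collars}

\begin{lemma}\label{collar}
\begin{enumerate}
\item Let $q$ be a holomorphic quadratic differential on $Y$ with $|q|\le1$. Then $\int|q|\le C$ along a perpendicular crossing of a collar, and $\int_\gamma|q|\le Cw_Y(\gamma)$ for every curve $\gamma$.
\item $\Lambda_\varphi\le b_Y+Cw_Y$ for $\varphi\in B_X$ and $Y=Y(\varphi)$.
\item If $d_T(Y,Y')\le R$, then $w_{Y'}+|b_{Y'}-b_Y|\le C_Rw_Y$.
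\end{enumerate}
\end{lemma}

\begin{proof}
(1) The annular cover of a short geodesic of length $\ell$ is $\{0<y<\pi\}/\ell\mathbb Z$, with metric $|dz|/\sin y$. Write $q=p(z)dz^2$ and expand $p$ in a Fourier series. The constant term is at most $1$, by the bound on the core. On the lines $y=\ell$ and $y=\pi-\ell$ we have $|p|\le C\ell^{-2}$. So the other terms add up to at most $C\ell^{-2}\exp(-2\pi y'/\ell)$ when $y'=\min(y,\pi-y)\ge2\ell$. It follows that $|q|\le C(y'+\ell/y')$. In terms of the signed distance $s$ to the core,
$$|q|\le C(\exp(-|s|)+\exp(|s|-W_\beta)).$$
This proves the first claim. Along a segment of $\gamma$ that crosses the collar, $s$ is monotone, so the integral of $|q|$ is at most $C$ plus the excess of its length over $2W_\beta$. Summing, and using $|q|\le1$ elsewhere, gives the second claim.

(2) Combine (1) with \eqref{trace}.

(3) A unit tangent vector to $\T(S)$ is represented by a harmonic Beltrami differential of norm at most $C$. Let $q$ be the corresponding quadratic differential. Gardiner's formula and (1) give $|\dot\ell(\gamma)|\le C\int_\gamma|q|\le Cw(\gamma)$. By \eqref{ext}, $|\dot b(\gamma)|\le2\sum i(\gamma,\beta)\le w(\gamma)$. Thus $|\dot w|\le Cw$, and we integrate along a Teichm\"uller geodesic.
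\end{proof}

\subsection{Proof of Proposition \ref{rigid}}
Suppose that $d_T(Y_k,\tilde Y_k)\ge\delta>0$ along a subsequence. Let $h_k:\HH\to\HH$ lift the Teichm\"uller map. Let $\Psi_k$ be the corresponding quasiconformal conjugacy from $\rho_k$ to $\tilde\rho_k$, so that $\Psi_kf_k=\tilde f_kh_k$.

The Douady--Earle extension \cite{DE} of $h_k|_\R$ is equivariant. So its dilatation is at least $\exp(2\delta)$, and nearly so at some point. Move this point to $i$, arrange that $h_k(i)=i$, and normalize the $2$-jets of $f_k,\tilde f_k$ at $i$. Along a subsequence we obtain quasiconformal limits $h,\Psi$ and univalent limits $f,\tilde f$, with $\Psi f=\tilde fh$. The dilatation of the extension at $i$ depends continuously on the boundary map. Hence $h|_\R$ is not M\"obius. We contradict this in each of three cases.

\medskip
{\bf Case 1.} {\it The injectivity radius of $Y_k$ at $i$ is bounded below.}

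Apply (L1). Each element of $G$ has bounded $b$ and $w$, so $\rho$ and $\Psi\rho\Psi^{-1}$ have the same squared traces. They are nonelementary, hence conjugate in $\mathrm{PSL}_2(\C)$. After composing $\Psi$ and $\tilde f$ with a M\"obius map, $\Psi$ commutes with $\rho(G)$. It then fixes the limit set pointwise.

The domains $f(\HH)$ and $\tilde f(\HH)=\Psi f(\HH)$ are invariant and simply connected, with quotients of finite area. So they are components of the ordinary set. If they were different, $\rho(G)$ would be quasi-Fuchsian \cite{Mas70}, and $\Psi$ would exchange the sides of a Jordan curve that it fixes pointwise. This is impossible, since $\Psi$ preserves orientation. Thus $\tilde f^{-1}f$ is a M\"obius map inducing the same conjugation on $G$ as $h$. So the two maps agree on $\R$.

\medskip
{\bf Case 2.} {\it The injectivity radius tends to $0$, and the short element is parabolic or its axis escapes to infinity.}

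The groups generated by the short elements converge to a parabolic one-parameter group. The map $h$ conjugates it to another one. In suitable coordinates $h(x+t)=h(x)+ct$, so $h|_\R$ is M\"obius.

\medskip
{\bf Case 3.} {\it A geodesic $\beta_k$ of length $\ell_k\to0$ stays at bounded distance.}

After a bounded change of normalization, $\beta_k$ acts by dilations on both copies of $\HH$. In the limit, $h$ conjugates the dilation group to itself. So there are $\alpha>0$ and $k_\pm\in\R$ with
$$h(x)=\exp(k_+)x^\alpha\quad(x>0),\qquad h(x)=-\exp(k_-)|x|^\alpha\quad(x<0).$$
The maps $f,\tilde f$ conjugate the dilation group to one-parameter M\"obius groups. Hence $\Phi=f\circ\exp$ and $\tilde\Phi=\tilde f\circ\exp$ extend to locally injective meromorphic functions on $\C$. In particular $f,\tilde f$ extend across $\R\setminus\{0\}$.

For real $x\ne0$, let $v_s$ be the geodesic from $i|x|$ to $x$, and put $W=\log(1/\ell_k)$. The base point of $v_W$ lies on the boundary of the collar, where the injectivity radius is bounded below. By (L1), it is moved a bounded distance by some $a_k(x)\in\Gamma$ which does not commute with $\beta_k$.

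\smallskip
{\bf Claim.} {\it Along a subsequence, $\ell_k\rho_k(a_k(x))$ tends to a nonzero nilpotent matrix $n(x)$ with fixed point $f(x)$.}
\smallskip

Write $P_k=\rho_k(a_k(x))$. By \eqref{frame} and Lemma \ref{collar}(1),
$$\|E_k(v_s)^{-1}P_kE_k(v_s)\|\le C\exp(W-s),\qquad0\le s\le W.$$
Here and below the constants may depend on $x$. In particular $\ell_kP_k$ is bounded. Next, $Q_k=\rho_k(\beta_k)=\pm\mathrm{Id}+O(\ell_k)$. By J\o rgensen's inequality \cite{Jor},
$$\tfrac12\le|\tr[P_k,Q_k]-2|=|\det(P_kQ_k-Q_kP_k)|\le C\ell_k^2\|P_k\|^2.$$
Since $\tr P_k$ is bounded, a limit $n(x)$ is nonzero and nilpotent. It satisfies $\|E(v_s)^{-1}n(x)E(v_s)\|\le C\exp(-s)$ for all $s\ge0$. Now $E(v_s)=A_sv_s$, where $A_s$ osculates $f$ at the base point of $v_s$ and converges as $s\to\infty$. A nilpotent matrix contracted in this way must fix $\lim A_s(x)=f(x)$. This proves the claim.

\smallskip
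Conjugating by $\Psi_k$, we see that $\tilde\rho_k(a_k(x))$, divided by its norm, subconverges to a nilpotent matrix with fixed point $\Psi f(x)$.

Let $x>0>y$ and $\gamma_k=a_k(x)a_k(y)$. In the tree dual to the lifts of $\beta_k$, the two factors fix adjacent vertices but not the edge between them. So $i(\gamma_k,\beta_k)=2$. Also $\ell_{Y_k}(\gamma_k)\le4W+C$. Hence $w(\gamma_k)$ is bounded and $b(\gamma_k)=2W+O(1)$. By hypothesis, $\ell_k^2\tr\rho_k(\gamma_k)$ and $\ell_k^2\tr\tilde\rho_k(\gamma_k)$ have the same limit $\tr(n(x)n(y))$. This limit is nonzero if $f(x)\ne f(y)$.

Choose intervals $I_+\subset\R_+$ and $I_-\subset\R_-$ such that $f$ is injective on $I_+\cup I_-$. For $x_1,x_2\in I_+$ and $y_1,y_2\in I_-$, the quotient
$$\frac{\tr(n(x_1)n(y_1))\,\tr(n(x_2)n(y_2))}{\tr(n(x_1)n(y_2))\,\tr(n(x_2)n(y_1))}$$
is the square of a cross-ratio of the four fixed points. It is unchanged when the matrices are rescaled. So $\Psi$ preserves these squared cross-ratios. By continuity from $x_1=x_2$, it preserves the cross-ratios themselves. Thus $\tilde fh=\Psi f=Af$ on $I_+\cup I_-$ for a M\"obius map $A$.

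By analytic continuation, for all $z\in\C$,
$$\tilde\Phi(\alpha z+k_+)=A\Phi(z),\qquad\tilde\Phi(\alpha z+k_-+i\pi)=A\Phi(z+i\pi).$$
So $p=k_--k_++i\pi(1-\alpha)$ is a period of $\tilde\Phi$, and $p/\alpha$ is a period of $\Phi$. Both functions are injective on a horizontal strip of height $\pi$, and one of $|\Im p|$, $|\Im p|/\alpha$ is less than $\pi$. Therefore $p=0$, which means that $h|_\R$ is linear. \qed

\section{Degrees of traces}\label{s:deg}

In the third step we introduce two of the three terms of $F$. From now on $U$ is a component of $\mathcal L\cap B_X$, the line $\mathcal L$ is identified with $\C$, and $g:\HH\to U$ is conformal (Lemma \ref{disk}). In arguments by contradiction, $X$, $\mathcal L$, $U$ and $g$ may all vary along the sequence.

Write $Y_I=Y(\lambda_I)$, and $e_I,b_I,w_I$ for the length functions of $Y_I$. By the Schwarz lemma,
\begin{equation}\label{speed}
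d_T(Y_I,Y_J)\le\tfrac m2\log2+C,\qquad J\in D_m(I).
\end{equation}
Put $\kappa_I(\lambda)=(1+|\lambda-\lambda_I|/r_I)^{3/4}$, and define the \emph{degrees}
$$N(I)=1+\sup_{\gamma,\lambda}\frac{\Lambda_\lambda(\gamma)}{e_I(\gamma)\kappa_I(\lambda)},\qquad
N^*(I)=1+\sup_{\gamma,\lambda}\frac{(\Lambda_\lambda(\gamma)-b_I(\gamma))^+}{w_I(\gamma)\kappa_I(\lambda)}.$$
Here $\gamma$ runs over all curves and $\lambda$ over the whole line. Both degrees are finite by \eqref{order}, because $\ell_X$ is bounded by multiples of $e_I$ and of $w_I$. For $J\in D_1(I)$ we have $\kappa_I\asymp\kappa_J$. So \eqref{ext} and Lemma \ref{collar}(3) give
\begin{equation}\label{incr}
N(J)\asymp N(I),\qquad N^*(J)\asymp N^*(I).
\end{equation}
Using the Teichm\"uller norm, define the \emph{energy}
$$\mathcal E(I)=\iint_{I\times[|I|/2,|I|]}\|(Y\circ g)'\|^2\,dx\,dy.$$

\begin{proposition}[Decay of degrees]\label{decay}
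There are $m_0,m_1\ge1$ and $\eta_0,C_0>0$, depending only on $S$, such that every $\eta_0$-flat interval $I$ satisfies
\begin{align}
N(J)&\le\tfrac14N(I)+C_0,&&J\in D_{m_0}(I),\label{dN}\\
\log N^*(J)&\le\log N^*(I)-\log2+C_0\mathcal E(I),&&J\in D_{m_1}(I).\label{dN*}
\end{align}
\end{proposition}

Let $K_m(I)$ be the image under $g$ of $\{z:|z-z_I|\le6|I|,\ \Im z\ge2^{-m-1}|I|\}$. Its image under $Y$ has diameter at most $C_m$.

\begin{lemma}\label{shrink}
Let $m\ge1$, and let $I$ be sufficiently flat in terms of $m$. Let $P,Q\ge0$, and let $u$ be subharmonic on $\C$, with $u\le P\kappa_I$ on $\C$ and $u\le Q$ on $K_m(I)$. Then
$$u\le Q+C2^{-3m/4}P\kappa_J\quad\text{on }\C,\qquad J\in D_m(I).$$
\end{lemma}

\begin{proof}
Work in the chart at $I$ and put $s=2^{-m}$, so that $r_I\asymp1$ and $r_J\asymp s$. Let $t$ be the distance to $\lambda_J$. Then $t^{3/4}\le Cs^{3/4}\kappa_J$, so it suffices to show $u\le Q+CPt^{3/4}$. This is clear for $t\ge1$. By flatness, the upper half of the disk $\{t\le2\}$ lies in $K_m(I)$. In the lower half, the harmonic measure of the semicircle is at most $Ct$, so $u\le Q+CPt$ there.
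\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Apply Lemma \ref{shrink} to $u=\Lambda_\lambda(\gamma)/e_I(\gamma)$. We may take $P=N(I)$, and $Q=C_m$ by \eqref{trace} and \eqref{ext}. By \eqref{speed}, $e_I\le C2^{m/2}e_J$. Hence $N(J)\le C_m+C2^{-m/4}N(I)$, which gives \eqref{dN}.

Next apply the lemma to $u=(\Lambda_\lambda(\gamma)-b_I(\gamma))/w_I(\gamma)$, using Lemma \ref{collar}(2) and (3). If $d_T(Y_I,Y_J)\le1$, we obtain $N^*(J)\le C_m+C2^{-3m/4}N^*(I)$. Choose $m_1$ so that the last coefficient is at most $1/4$.

\smallskip
{\bf Claim.} {\it If $I_k$ is a flat sequence with $\mathcal E(I_k)\to0$, then $Y\circ g$ is asymptotically constant on compact sets (after rescaling $I_k$ to $[0,1)$), and $N^*(I_k)\to\infty$.}
\smallskip

Compose $Y\circ g$ with the Bers embedding centered at $Y_{I_k}$. We get uniformly bounded holomorphic maps which vanish at $i$, and whose derivatives tend to zero in $L^2$ on a fixed box. So they tend to zero locally uniformly. The Ahlfors--Weill theorem gives the first assertion.

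Suppose that $N^*(I_k)$ is bounded along a subsequence. Let $\gamma_k$ be any curves with $w_{I_k}(\gamma_k)$ bounded, and put $t_k=\exp(-b_{I_k}(\gamma_k))\tr\rho_\lambda(\gamma_k)$. In the charts at $I_k$, these entire functions are locally uniformly bounded. As functions on $\T(S)$, they are uniformly bounded on the unit balls about $Y_{I_k}$, by Lemma \ref{collar}. The first assertion and the Schwarz lemma on Teichm\"uller disks show that every limit of $t_k$ is constant on $\HH$, hence on $\C$.

Along the segment from $\lambda_{I_k}$ to a nearest point of $\partial U$, the surface $Y$ leaves every compact set. Choose $\lambda_k$ on this segment with $d_T(Y(\lambda_k),Y_{I_k})=1$. These points are bounded in the charts, so $t_k(\lambda_k)-t_k(\lambda_{I_k})\to0$. As the curves $\gamma_k$ were arbitrary, this contradicts Proposition \ref{rigid}. The claim follows.

\smallskip
Thus there is $\delta>0$ such that $N^*(J)\le N^*(I)/2$ for all $J\in D_{m_1}(I)$, whenever $I$ is sufficiently flat and $\mathcal E(I)\le\delta$. When $\mathcal E(I)>\delta$, the inequality \eqref{dN*} follows from \eqref{incr} if $C_0$ is large.
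\end{proof}

\section{Moduli of short curves}

The fourth step bounds the rate at which a curve can be pinched in a flat region. For $z\in\HH$, write $\md_z(\beta)=\md_{Y(g(z))}(\beta)$.

\begin{proposition}[Slow pinching]\label{birth}
For every $K$ there is $C_K$ with the following property. Let $0<y_0<1$, and let $I$ be sufficiently flat in terms of $K$ and $y_0$. Suppose that $N(I)\le K$, and that $\beta$ is a simple curve with $2\le\md_{Y_I}(\beta)\le K$. Then
$$\int_I\md_{x+iy}(\beta)^{3/2}\,dx\le C_K|I|,\qquad y_0|I|\le y\le|I|.$$
\end{proposition}

The Schwarz lemma alone would allow a modulus that grows like a Poisson kernel, and then this integral would be unbounded as $y_0\to0$.

\begin{proof}
Otherwise there are $y_k,I_k,\beta_k$ for which the normalized integrals tend to infinity, with $I_k$ as flat as we please in terms of $y_k$. Rescale $I_k$ to $[0,1)$ and work in its chart. We may assume that $I_k$ is a flat sequence, and that $g_{I_k}$ is $1/k$-close to the identity in $C^1$ on $R_k=[0,1]\times[y_k,1]$.

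{\bf Step 1.} Apply (L1) to $Y_{I_k}$, with base point on $\beta_k$. Then $\beta_k=\iota_k(\beta)$ for a hyperbolic element $\beta\in G$. Since $N(I_k)\le K$, for each $a\in G$ we have
$$|\tr\rho_\zeta(\iota_ka)|\le2\exp\big(C_a(1+|\zeta|)^{3/4}\big),\qquad\zeta\in\C.$$
So (L2) applies to $\rho_{\zeta_k}\iota_k$ for every bounded sequence of points $\zeta_k$ of the sections. We may also assume that $t_k(\zeta)=\tr\rho_\zeta(\beta_k)$ converges to an entire function $t$ of order at most $3/4$.

By flatness, every point of $\overline\HH$ is a limit of such a sequence $\zeta_k$. A discrete faithful representation of $G$ has no elliptic elements. Therefore
\begin{equation}\label{omit}
t(\zeta)\notin(-2,2)\qquad\text{for }\Im\zeta\ge0.
\end{equation}

{\bf Step 2.} {\it Suppose that $t^2\not\equiv4$.}

If $t$ is not constant, then Hadamard's theorem shows that it has zeros $\zeta_j$, and that $t'/t=\sum1/(\zeta-\zeta_j)$. By \eqref{omit}, $\Im\zeta_j<0$ for all $j$. So $\Im(t'/t)<0$ on $\overline\HH$, and $t'$ has no zero there.

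In any case, the zeros of $t^2-4$ in $\overline\HH$ are simple. Hence, near the closed unit square, $|t_k^2-4|\ge c\min(1,\dist(\cdot,Z_k))$ for sets $Z_k$ of bounded cardinality. By \eqref{bers}, the integrand is at most $C(1+\dist(\cdot,Z_k)^{-3/4})$. Its integrals over the curves $g_{I_k}([0,1]+iy)$ are bounded, a contradiction.

{\bf Step 3.} {\it Suppose that $t^2\equiv4$.}

We show that the modulus is bounded on $R_k$. Let $\tau_k$ be the complex length of $\beta_k$, as in \eqref{bers}. On $R_k$ we have $\exp(\tau_k)\to1$ uniformly. At $i$, the inequality \eqref{bers} gives $\tau_k\to0$. By continuity, $\tau_k\to0$ uniformly on $R_k$.

Let $\rho$ be the limit representation at $i$. Choose $a,a'\in G$ such that $\rho(a),\rho(a')$ are loxodromic, and such that their attracting fixed points on $\partial\HH$ lie on different sides of the axis of $\beta$. This is possible because $\rho(G)$ is nonelementary and $G$ acts minimally on $\partial\HH$.

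For a parameter in $R_k$, let $u_k=(\log z)/\tau_k$ be the coordinate on $\overline\Omega\setminus\{0,\infty\}$ in which $\beta_k$ acts by $u\mapsto u+1$. Let $\sigma_k$ be the difference of the values of $u_k$ at the attracting fixed points of $\iota_ka'$ and $\iota_ka$. It is continuous on $R_k$. The annulus $u_k(\Omega)/\mathbb Z\subset\C/\mathbb Z$ separates these two values. Teichm\"uller's modulus theorem therefore gives
\begin{equation}\label{sigma}
\md(\beta_k)\le|\sigma_k|+C.
\end{equation}

Take any sequence of parameters in $R_k$. By (L2), after conjugation and passage to a subsequence, the representations of $G$ converge to a discrete faithful one in which $\beta$ acts by $z\mapsto z+1$. The limits of $a,a'$ do not fix $\infty$. The form $du_k$ is dual to the vector field whose time one map is $\beta_k$ and whose eigenvalues are $\pm\tau_k$. So $du_k\to dz$ locally uniformly on $\C$. Thus the integral of $du_k$ along the segment between the two fixed points is bounded. This integral differs from $\sigma_k$ by an element of $(2\pi i/\tau_k)\mathbb Z$. As the sequence was arbitrary, there is $C'$ such that for large $k$
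\begin{equation}\label{branch}
\sigma_k\in\mathbb D(0,C')+(2\pi i/\tau_k)\mathbb Z\quad\text{on }R_k.
\end{equation}

At the parameter $i$, join $f_k(i)$ to the attracting fixed point of $a$ by the forward orbit under $a$ of a fixed arc in $f_k(\HH)$. Do the same for $a'$. Since $\rho(a),\rho(a')$ are loxodromic, these paths converge uniformly to paths avoiding the fixed point of $\rho(\beta)$. So $\sigma_k$ is bounded at $i$.

For large $k$ the disks in \eqref{branch} are disjoint. By continuity, $\sigma_k$ stays in the central disk throughout $R_k$. Now \eqref{sigma} bounds the modulus, again a contradiction.
\end{proof}

\section{The dimension estimate}\label{s:final}

In this section $S$ is of spherical type. We construct the third term of $F$ and prove the following.

\begin{proposition}[Drift]\label{drift}
There are $A,\eta,T$, depending only on $S$, such that every section $U$ carries a function $F$ satisfying the hypotheses of Proposition \ref{crit}.
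\end{proposition}

\subsection{Cross-ratios}
Let $\varrho$ be the density of the hyperbolic metric of $\C\setminus\{0,1\}$.

\begin{lemma}\label{cross}
There are finitely many holomorphic maps $\chi:\T(S)\to\C\setminus\{0,1\}$, each with a set $\mathcal S_\chi$ of simple curves, such that:
\begin{enumerate}
\item $\|\nu\|^2\asymp\sum_\chi\varrho(\chi)^2|d\chi(\nu)|^2$ for all tangent vectors $\nu$;
\item $\log^+|\chi(Y)|\le C(1+\sup_{\beta\in\mathcal S_\chi}\md_Y(\beta))$;
\item $\sup_{\beta\in\mathcal S_\chi}\md_Y(\beta)$ is bounded when $\chi(Y)$ stays in a compact subset of $\C\setminus\{0,1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a sphere with $n$ punctures. For each four punctures take a cross-ratio $\chi$, and let $\mathcal S_\chi$ consist of the curves separating them into two pairs. An annulus around such a curve is essential in the four-punctured sphere, which gives (3). Put the four points at $0,1,\chi,\infty$, and cut $\{1<|z|<|\chi|\}$ along the circles through the other punctures. This gives (2).

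One inequality in (1) is the Schwarz lemma. For the other, recall that the Teichm\"uller metric for four punctures is the hyperbolic metric. By duality, it suffices to write each integrable differential $q=q(z)dz^2$ as a sum of differentials with at most four poles, whose $L^1$ norms add up to at most $C\|q\|_1$.

Suppose that $q$ has at least five poles, one of them at $\infty$. Let $p_1,p_2$ be the closest pair of finite poles, and $p_3$ the next finite pole nearest to $p_2$. Put $\delta=|p_1-p_2|$, $R=|p_2-p_3|$ and $r=\operatorname{Res}_{p_1}q$. Then
$$q_0=\frac{r(p_1-p_2)(p_1-p_3)}{(z-p_1)(z-p_2)(z-p_3)}\quad\text{satisfies}\quad\|q_0\|_1\le C|r|\delta\Big(1+\log\frac R\delta\Big).$$
Integrate $q$ over the circles $|z-p_1|=t<\delta$, and $(z-p_2)q$ over the circles $|z-p_2|=t\in(\delta,R)$. This gives $\|q\|_1\ge2\pi|r|\delta\max(1,\log(R/\delta))$. So $\|q_0\|_1\le C\|q\|_1$. Since $q-q_0$ has fewer poles, induction proves (1).

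For the other three surfaces, the hyperelliptic involution acts trivially on $\T(S)$. It identifies $\T(S)$ isometrically with the Teichm\"uller space of a sphere with $4$, $5$ or $6$ punctures. Take the same $\chi$, and the components of the preimages of the same curves. The extremal annulus of each simple curve is invariant under the involution. So corresponding moduli agree up to a factor of two, and (2) and (3) persist.
\end{proof}

Following Carlson and Griffiths \cite{CG}, choose a smooth function $P_0\ge0$ on $\C\setminus\{0,1\}$ which equals $\log\big|\log|\chi-p|\big|$ near $p=0,1$, and equals $\log\log|\chi|$ near $\infty$. Then
$$|\nabla P_0|\le C\varrho,\qquad|\Delta P_0|\le C\varrho^2,\qquad\Delta P_0\le-c\varrho^2+C(1+|\chi|^2)^{-2}.$$
Regard each $\chi$ as a function on $\HH$, by composing with $Y\circ g$. Put $P=\sum_\chi P_0\circ\chi$ and $P(I)=P(z_I)$. Then $|\nabla P|\le C/y$ and $|\Delta P|\le C/y^2$. In particular, $P(I)$ has bounded increments.

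Rescale $I$ to $[0,1)$, put $s=2^{-m}$, and define
$$\Xi_m=\int_s^1\!\!\int_0^1y\|(Y\circ g)'\|^2dx\,dy,\qquad\Theta_m=\sum_\chi\int_s^1\!\!\int_0^1\frac{y|\chi'|^2}{(1+|\chi|^2)^2}\,dx\,dy.$$
Any smooth function $p$ of $y$ satisfies
\begin{equation}\label{taylor}
\int_s^1(y-s)p''(y)\,dy=p(s)-p(1)+(1-s)p'(1).
\end{equation}
Take $p(y)=\int_0^1P\,dx$. Then $p''=\int_0^1\Delta P\,dx+O(1/y)$, while $p(1)=P(I)+O(1)$ and $p(s)=\mathbb E_mP(I)+O(1)$. Replacing $y-s$ by $y$ costs $O(1)$. By Lemma \ref{cross}(1), there is $c_0>0$ with
\begin{equation}\label{dP}
\mathbb E_mP(I)-P(I)\le-c_0\Xi_m+C\Theta_m+C.
\end{equation}

\begin{lemma}\label{flux}
Let $I_k$ be a flat sequence with $N(I_k)$ bounded. Then, along a subsequence, $\limsup_k\Theta_m(I_k)=o(m)$ as $m\to\infty$.
\end{lemma}

\begin{proof}
For a fixed generation, the subintervals of $I_k$ also form flat sequences. By \eqref{dN} and \eqref{incr}, there is $K$ independent of $m$ such that
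\begin{equation}\label{NK}
N(J)\le K\qquad\text{for }J\in D_j(I_k),\ j\le m,\ k\text{ large}.
\end{equation}

Fix $\chi$, and pass to a subsequence so that $\chi(z_{I_k})$ converges in the sphere. If the limit is $0$, $1$ or $\infty$, then $\chi$ tends to it locally uniformly, and its contribution to $\Theta_m$ tends to zero. Otherwise, by Lemma \ref{cross}(3), we may enlarge $K$ so that $\md_{Y_{I_k}}\le K$ on $\mathcal S_\chi$.

Let $s\le y\le1$, and suppose that $\beta\in\mathcal S_\chi$ has $\md_{x+iy}(\beta)$ larger than a suitable constant. Follow the dyadic intervals $J\ni x$ with $y\le|J|\le1$. The modulus of $\beta$ changes by a bounded factor at each step. So, enlarging $K$ once more, one of these intervals satisfies $2\le\md_{Y_J}(\beta)\le K$. Each $J$ has at most $d$ such curves. Summing Proposition \ref{birth} over all $J$, we get for large $k$
$$\int_0^1\sup_{\beta\in\mathcal S_\chi}\md_{x+iy}(\beta)^{3/2}\,dx\le C_K(m+1).$$
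Put $\psi=\log(1+|\chi|^2)$. By Lemma \ref{cross}(2) and H\"older's inequality,
$$\int_0^1\psi(x+iy)\,dx\le C_Km^{2/3},\qquad s\le y\le1.$$

Let $0\le\theta\le1$ be smooth with compact support in $(0,1)$. Apply \eqref{taylor} to $p(y)=\int\psi\theta\,dx$. Here $p''=\int\theta\Delta\psi\,dx-\int\psi\theta''dx$, and $p'(1)$ is bounded. Thus
$$\int_s^1\!\!\int_0^1(y-s)\,\theta\,\Delta\psi\,dx\,dy\le C_{K,\theta}\,m^{2/3}.$$
Since $\Delta\psi=4|\chi'|^2/(1+|\chi|^2)^2\le C/y^2$, the contribution of $\chi$ to $\Theta_m$ is at most $C_{K,\theta}m^{2/3}+Cm\int_0^1(1-\theta)\,dx+C$. The last integral can be made arbitrarily small.
\end{proof}

\subsection{Proof of Proposition \ref{drift}}
Put $A_2=2C_0/c_0$, and define
$$F=A_1\log N+A_2P+\log N^*,$$
where $A_1$ is chosen below. This function is nonnegative and has bounded increments. It suffices to show that every flat sequence $I_k$ has a subsequence along which $\mathbb E_mF(I_k)\le F(I_k)-1$ for a fixed $m$. Indeed, if no $\eta,T$ existed, there would be $1/k$-flat intervals $I_k$ for which no $m\le k$ works.

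\medskip
{\bf Case 1.} {\it $N(I_k)$ is unbounded.}

Along a subsequence, \eqref{dN} gives $N(J)\le N(I_k)/2$ for $J\in D_{m_0}(I_k)$. Hence
$$\mathbb E_{m_0}F-F\le-A_1\log2+C(A_2+1)m_0.$$
We fix $A_1$ so that the right side is at most $-1$.

\medskip
{\bf Case 2.} {\it $N(I_k)$ is bounded.}

Let $m$ be a multiple of $m_1$, and let $k$ be large. Apply \eqref{dN*} in the generations $0,m_1,\dots,m-m_1$. The boxes defining the energies have disjoint interiors, and $|J|\le2y$ on the box of $J$. So
$$\mathbb E_m\log N^*-\log N^*\le-\frac m{m_1}\log2+2C_0\Xi_m.$$
Add $A_2$ times \eqref{dP}. The terms with $\Xi_m$ cancel, and \eqref{NK} gives
$$\mathbb E_mF-F\le A_1\log K-\frac m{m_1}\log2+CA_2(\Theta_m+1).$$
By Lemma \ref{flux}, the right side is at most $-1$ for some fixed $m$ and all large $k$ in a subsequence. \qed

\subsection{Proofs of the main results}
Theorem \ref{sections} follows from Propositions \ref{drift} and \ref{crit}.

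\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $V$ is a ball. By Lemma \ref{disk}, there are $\varphi\in V\cap B_X$ and $\varphi'\in V\setminus\overline{B_X}$. Consider the complex lines parallel to $\varphi'-\varphi$ that pass close to $\varphi$. They form an open set in $\C^{d-1}$. Each contains a segment in $V$ from $B_X$ to its exterior. By Theorem \ref{sections}, each meets $\partial B_X\cap V$ in a set of dimension at least $1+\varepsilon$.

For a linear projection $\pi$ onto $\R^k$ and a Borel set $Z$, the slicing inequality \cite[Theorem 7.7]{Mat} states that
$$\int^*\mathcal H^t(Z\cap\pi^{-1}(y))\,dy\le C\mathcal H^{t+k}(Z).$$
With $k=2d-2$, it gives $\Hdim(\partial B_X\cap V)\ge2d-2+(1+\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{qf}]
Projective structures with cusps at the punctures form a holomorphic affine bundle over Teichm\"uller space, with fibers $Q(X)$. The holonomy map is a local biholomorphism \cite{Hub81,Luo}. The union of the slices $B_X$ is open in this bundle, and each $\partial B_X$ is mapped into the boundary of quasi-Fuchsian space. In a local trivialization, apply Theorem \ref{sections} to an open set of parallel lines in the fibers. Then use the slicing inequality with $k=4d-2$.
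\end{proof}

\subsection{A concluding remark}\label{s:remark}
Sections 2--6 hold for every surface of finite type. The assumption on $S$ supplies the functions $\chi$, through which motion in the thick part of moduli space forces curves to be pinched. For $g\ge3$ the moduli space $\mathcal M_g$ contains complete curves, so no such functions exist. To treat these surfaces in the same way, one would have to exclude half-plane limits of sections along which the surface keeps moving without any curve being pinched. We have not been able to do this.

\end{document}
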